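\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title[Stable solutions for L\'evy operators]{On stable solutions of semilinear equations driven by L\'evy operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an interior H\"older estimate, independent of $f$, for stable solutions of
$$Lu=f(u)$$
in dimension $n<4+2s$, where $L$ is any symmetric L\'evy operator of order $2s$ and $f$ is convex and nondecreasing. We also show that the Joseph-Lundgren exponent is not determined by the dimension and the order of $L$. For $L=-\Delta$ and $f\ge0$, the same method gives an optimal $H^3$ estimate in every dimension.
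\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, $n\ge1$ and $f\in C^1(\R)$ is convex and nondecreasing. A solution of
\begin{equation}\label{loc}
-\Delta u=f(u)
\end{equation}
is called stable if the operator $-\Delta-f'(u)$ is nonnegative. For power nonlinearities, Farina \cite{Fa} showed that nontrivial entire stable solutions exist only at or above the Joseph-Lundgren exponent. For general $f\ge0$, Cabr\'e and Capella \cite{CC} proved that radial stable solutions are bounded if $n\le9$, and that they belong to $H^3$ for every $n$. The first of these two statements was extended to nonradial solutions by Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS}, who also obtained a $W^{1,2+\eps}$ estimate in all dimensions. See Dupaigne-Farina \cite{DF} for the corresponding Liouville theorem and Figalli-Franceschini \cite{FF} for partial regularity.

Much of this theory has been carried over to the fractional laplacian. For $0<s<1$ and $n>2s$, let $p_S=\frac{n+2s}{n-2s}$, and let $p_{JL}(n,s)$ be the smallest $p>p_S$ such that
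\begin{equation}\label{JL}
p\,\frac{\Gamma(\frac n2-\frac s{p-1})\Gamma(s+\frac s{p-1})}{\Gamma(\frac s{p-1})\Gamma(\frac{n-2s}2-\frac s{p-1})}\le\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2},
\end{equation}
or $+\infty$ if there is none. D\'avila, Dupaigne and Wei \cite[Theorems 1.1 and 1.2]{DDW} proved that $(-\Delta)^su=|u|^{p-1}u$ has no nontrivial entire solution of finite Morse index if $p_S<p<p_{JL}(n,s)$, and that it has a bounded positive stable solution whenever $p>p_S$ satisfies \eqref{JL}. For general nonnegative convex $f$, a H\"older estimate was obtained by Cabr\'e and Sanz-Perela \cite{CSP} when $s=1/2$ and $n\le4$, and recently by Xiao \cite{X} in the optimal range of $n$ and $s$.

Under blow-up, a second order elliptic operator with continuous coefficients becomes the laplacian, up to a linear change of variables. A nonlocal operator has many other possible limits. For this reason, the first footnote of \cite{DDW} raises the regularity problem for general Markov generators, and in particular for the operators with symbol
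\begin{equation}\label{stable}
\int_{S^{n-1}}|\omega\cdot\xi|^{2s}\,\mu(d\omega),
\end{equation}
where $\mu$ is an arbitrary finite symmetric measure. For these, neither rotation invariance nor the Caffarelli-Silvestre extension is available. The known arguments that need no such structure are those of Nedev \cite{Ne} and Crandall-Rabinowitz \cite{CR}. In the nonlocal form given by Ros-Oton and Serra \cite{RS1}, they require $n<4s$, or $n<10s$ if $f$ behaves like a power or an exponential. When $s$ is small, they apply in no dimension.

Here we solve this problem in dimensions $n\le4$, for all $s$, all nondegenerate $\mu$ and all convex nondecreasing $f$. More generally, given $s\in(0,1]$ and $\Lambda\ge1$, we consider
$$
Lu(x)=-\operatorname{div}(a\nabla u)(x)+\frac12\int_{\R^n}\big(2u(x)-u(x+z)-u(x-z)\big)\,\nu(dz).
$$
Here $a\ge0$ is a constant symmetric matrix and $\nu\ge0$ a symmetric measure, with $a=0$ if $s<1$ and $\nu=0$ if $s=1$. Our only assumption is that the symbol $\psi(\xi)=a\xi\cdot\xi+\int(1-\cos z\cdot\xi)\,\nu(dz)$ satisfies
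\begin{equation}\label{ell}
\Lambda^{-1}|\xi|^{2s}\le\psi(\xi)\le\Lambda|\xi|^{2s}.
\end{equation}
This covers \eqref{stable} whenever $\mu$ is not supported in a hyperplane, as well as all even measurable kernels comparable to $|z|^{-n-2s}$. The associated bilinear form is
$$
\cE(v,\varphi)=\int a\nabla v\cdot\nabla\varphi+\frac12\iint\big(v(x+z)-v(x)\big)\big(\varphi(x+z)-\varphi(x)\big)\,\nu(dz)\,dx,
$$
and we write $\cE(v)=\cE(v,v)$. Given an open set $\Omega$ and $g\in L^\infty(\Omega)$, a \emph{stable solution} of
\begin{equation}\label{eq}
Lu=f(u)+g\quad\text{in }\Omega
\end{equation}
is a function $u\in L^\infty(\R^n)$ which solves \eqref{eq} in the sense of distributions and satisfies
$$
Q(\varphi):=\cE(\varphi)-\int f'(u)\varphi^2\ge0\quad\text{for all }\varphi\in C_c^\infty(\Omega).
$$
Boundedness is assumed only qualitatively. The main result is the following a priori estimate.

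\begin{theorem}\label{main}
Assume that $n<4+2s$ and $0<\theta<\min\{1,\,2s,\,2+s-\frac n2\}$. Let $u$ be a stable solution of \eqref{eq} in $B_1$. Then
\begin{equation}\label{est1}
\|u\|_{C^\theta(B_{1/2})}\le C\big(\|u\|_{L^1(B_1)}+\|u\|_{L^\infty(\R^n\setminus B_{1/2})}+\|g\|_{L^\infty(B_1)}\big).
\end{equation}
If in addition $\nu(dz)\le\Lambda|z|^{-n-2s}dz$, then
\begin{equation}\label{est2}
\|u\|_{C^\theta(B_{1/2})}\le C\Big(\int_{\R^n}\frac{|u(x)|}{(1+|x|)^{n+2s}}\,dx+\|g\|_{L^\infty(B_1)}\Big).
\end{equation}
The constant $C$ depends only on $n,s,\Lambda,\theta$.
\end{theorem}

\begin{corollary}\label{univ}
In the setting of Theorem \ref{main}, assume that $s<1$, $g=0$, $u\ge0$ in $\R^n$, and that $\nu$ has a density between $\Lambda^{-1}|z|^{-n-2s}$ and $\Lambda|z|^{-n-2s}$. Then
$$\|u\|_{C^\theta(B_{1/2})}\le C\sup_{t\ge0}\big(Ct-f(t)\big)_+.$$
\end{corollary}

The right-hand side is finite if $f$ is superlinear. So, for such kernels and $n<4+2s$, the extremal solution of the Dirichlet problem for $Lu=\lambda f(u)$ is locally H\"older continuous in any bounded domain. We also obtain a Liouville theorem.

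\begin{theorem}\label{liou}
Let $u$ be a bounded stable solution of $Lu=f(u)$ in $\R^n$.
\begin{itemize}
\item If $n\le4+2s$, then $u$ is constant.
\item If $u\ge0$, $f(t)=t_+^p$ with $p>1$, and $n\le4+2s\frac{p+1}{p-1}$, then $u\equiv0$.
\end{itemize}
\end{theorem}

\begin{rmk}
We do not claim that these ranges of $n$ are optimal. Larger ones are known for $-\Delta$ and $(-\Delta)^s$. For small $s$, the fractional laplacian has singular stable solutions in dimension $8$ (see \cite{RO,X}). Thus the dimensions in which it remains undecided whether regularity holds for all $s$ and all $L$ are $5$, $6$ and $7$.
\end{rmk}

The sharp exponent of \cite{DDW} does not carry over to other operators of the same order, even to those close to $(-\Delta)^s$.

\begin{theorem}\label{counter}
Let $0<s<1$ and assume that $p_{JL}(n,s)<\infty$, as is the case for large $n$. There exist an operator $L$ with symbol \eqref{stable} and an exponent $p\in(p_S,p_{JL}(n,s))$ such that $Lu=u^p$ has a bounded positive stable solution in $\R^n$. The measure $\mu$ can be taken with a smooth density, arbitrarily close to a positive constant.
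\end{theorem}

For the laplacian, our method extends the second statement of Cabr\'e and Capella to nonradial solutions. To our knowledge, this is new as well.

\begin{theorem}\label{H3}
Let $n\ge1$ be arbitrary, and let $u\in C^2(B_1)$ be a stable solution of \eqref{loc} with $f(u)\ge0$. Then
$$\|u\|_{H^3(B_{1/2})}\le C(n)\,\|u\|_{L^1(B_1)}.$$
If $n\ge2$, then $H^3$ cannot be replaced by $H^{3+\eps}$ for any $\eps>0$.
\end{theorem}

\begin{rmk}
Hence extremal solutions of \eqref{loc} belong to $H^3_{loc}$ in all dimensions. By the fine properties of Sobolev functions \cite{AH}, the set where they equal $+\infty$ has Hausdorff dimension at most $n-6$.
\end{rmk}

Theorems \ref{main}, \ref{liou} and \ref{H3} rest on a single estimate, valid in every dimension, which bounds $(-\Delta u)_+$ in $H^s$. When $\nu$ or $g$ is rough, $u$ need not have two derivatives, so we state it for an approximate laplacian. Fix $0<\theta<\min\{1,2s\}$ and set
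$$
A_hv(x)=h^{-2}\int_{B_1}\big(v(x)-v(x+hz)\big)k(z)\,dz,\qquad k(z)=c\,|z|^{-n-\theta/2},
$$
with $c$ such that $\int_{B_1}z_1^2\,k=2$. Fix also $\eta\in C_c^\infty(B_{3/2})$ with $0\le\eta\le1$ and $\eta=1$ in $B_1$.

\begin{theorem}\label{key}
Let $u\in C^\theta(\R^n)$ be a stable solution of \eqref{eq} in $B_5$, with $g$ extended by zero. For $0<h\le1$, let $w=A_hu$, $e=\|A_hg\|_{H^{-s}(\R^n)}$ and
$$
m=\|w_+\|_{L^2(B_5)}+\int_{|z|>1}\|w_+\|_{L^2(B_4(z))}\,\nu(dz)+e+\big(e\,\|w\|_{L^\infty(\R^n)}\big)^{1/2}.
$$
Then, for all $\eps>0$ and $b\in\R$,
\begin{align}
\|\eta w_+\|_{H^s(\R^n)}&\le Cm,\label{keya}\\
\|w_+\|_{L^2(B_1)}&\le\eps m+C_\eps\|u-b\|_{L^1(B_3)}.\label{keyb}
\end{align}
The constants depend only on $n,s,\Lambda,\theta$ and, for $C_\eps$, on $\eps$.
\end{theorem}

By convexity, $w$ is a subsolution of the linearized equation. Testing stability with $w_+$ bounds the integral of the convexity defect against $w_+$; for $L=-\Delta$ this is Nedev's inequality \cite{Ne}. The new point is that $w_+$ can be replaced there by its least superharmonic majorant, which dominates its averages at all scales. This allows us to treat each level set of $f'(u)$ at its own scale. We also bound the interaction between $w_+$ and $w_-$. A similar interaction, for first derivatives, was used by Cinti, Serra and Valdinoci \cite{CSV}.

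Section \ref{s:lin} contains two linear lemmas, from which Theorem \ref{key} is derived in Section \ref{s:key}. We then prove Theorem \ref{H3} (Section \ref{s:loc}) and Theorem \ref{liou} (Section \ref{s:ent}). Theorem \ref{main} and its corollary are proved in Section \ref{s:blow}, by a blow-up scheme of the type used in \cite{Si,RS2}. Section \ref{s:con} is devoted to Theorem \ref{counter}.

\section{Linear estimates}\label{s:lin}

Unless otherwise stated, constants depend only on $n,s,\Lambda,\theta$. We write $\beta_r=|B_r|^{-1}\one_{B_r}$, and $H^s_0(B)$ is the space of functions in $H^s(\R^n)$ vanishing outside the ball $B$. On $H_0^s(B_5)$, $\cE^{1/2}$ is equivalent to the $H^s$ norm. Averaging \eqref{ell} over $|\xi|\le1/r$ gives $\int\min\{1,|z|^2/r^2\}\,\nu(dz)\le Cr^{-2s}$. Hence
\begin{equation}\label{nu}
|a|+\int_{|z|\le1}|z|^2\,\nu(dz)+\int_{|z|>1}|z|^s\,\nu(dz)\le C.
\end{equation}
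If $u$ is a stable solution, $b_1>0$ and $T$ is an invertible matrix, then $b_1u(x_0+Tx)+b_2$ is a stable solution of an equation of the same type. When $T$ is a dilation, $\Lambda$ is unchanged.

We use two known facts.
\begin{itemize}
\item If $v\in L^\infty(\R^n)$ and $Lv\in L^\infty(B_1)$, then $\|v\|_{C^\theta(B_{1/2})}\le C(\|v\|_{L^\infty(\R^n)}+\|Lv\|_{L^\infty(B_1)})$; see \cite[Section 2.4]{FR}.
\item The absorption lemma (see \cite{Si} and \cite[Appendix A]{CFRS}). Let $\sigma\ge0$ be a finite function of the balls contained in $B_{3/4}$, subadditive under finite coverings, and let $N\ge0$. There is $\eps=\eps(n,N)>0$ such that, if
$$r^N\sigma(B_{r/12}(y))\le\eps\,r^N\sigma(B_r(y))+M\quad\text{whenever }B_r(y)\subset B_{3/4},$$
then $\sigma(B_{2/3})\le C(n,N)M$.
\end{itemize}

By Green's formula for spherical means,
\begin{equation}\label{rho}
A_hv=-\Delta(\rho_h*v),\qquad\rho_h=h^{-n}\rho(\cdot/h),
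\end{equation}
where $\rho$ is a radial probability density supported in $\overline{B_1}$. Thus $|A_hv|\le\|\Delta v\|_{L^\infty}$, and $A_h\to-\Delta$ as $h\to0$. Moreover $|A_hv|\le Ch^{\theta-2}[v]_{C^\theta}$, and $A_h$ maps $L^2$ to $H^{-s}$ since its order is $\theta/2<s$.

\begin{lemma}\label{sparse}
There is $\delta>0$ with the following property. Let $h,R>0$, and let $v\in C^\theta(\R^n)$ be nonnegative with $|\{v>0\}\cap B_{13R}|\le\delta R^n$. Then
$$\int_{B_R}(A_hv)_+\le C\int_{B_{13R}}(A_hv)_-.$$
\end{lemma}

\begin{proof}
By scaling, we may take $h=1$. Write $A=A_1$ and $I=\int_{B_{13R}}(Av)_-$. Let $\zeta\in C_c^\infty(B_{2R})$ be a standard cut-off function, equal to $1$ in $B_R$. Then $A\zeta\le0$ outside $B_{2R}$, and $A\zeta\le C\min\{R^{-\theta/2},R^{-2}\}$ everywhere. So
$$
\int_{B_R}(Av)_+\le\int vA\zeta+I\le C\min\{R^{-\theta/2},R^{-2}\}\int_{B_{2R}}v+I,
$$
and it suffices to prove that
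\begin{equation}\label{poinc}
\int_{B_{2R}}v\le C\max\{R^{\theta/2},R^2\}\,I.
\end{equation}

Let $B$ be a ball of radius $r\le1/2$, on at least half of which $v$ vanishes. If $y\in B$ and $v(y)=0$, then $(Av)_-(y)\ge cr^{-n-\theta/2}\int_Bv$. Integrating over such $y$, we get
\begin{equation}\label{small}
\int_Bv\le Cr^{\theta/2}\int_B(Av)_-.
\end{equation}
This gives \eqref{poinc} when $R\le1/4$.

Now let $R>1/4$. Let $G$ be the radial solution of $-\Delta G=\beta_1-\beta_{8R}$ which vanishes outside $B_{8R}$. Then $G\ge0$ and $\int G\le CR^2$. By \eqref{rho},
$$\beta_{8R}*\rho*v=\beta_1*\rho*v-G*Av.$$
Since $\beta_{8R}*\rho=|B_{8R}|^{-1}$ in $B_{4R}$, it follows that for $y\in B_R$,
\begin{equation}\label{large}
R^{-n}\int_{B_{2R}}v\le C\int_{B_2(y)}v+C\,G*(Av)_-(y).
\end{equation}
Call $y$ good if $|\{v>0\}\cap B_3(y)|\le\frac12|B_{1/2}|$. We have $B_3(y)\subset B_{13R}$. So, if $\delta$ is small, Fubini's theorem shows that the good points fill at least half of $B_R$. At a good point, covering $B_2(y)$ by balls of radius $1/2$ and using \eqref{small} gives $\int_{B_2(y)}v\le C\int_{B_3(y)}(Av)_-$. Integrating \eqref{large} over the good points, we obtain \eqref{poinc}.
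\end{proof}

The second lemma is a form of the weak Harnack inequality.

\begin{lemma}\label{harnack}
There is $r_0\in(0,1/4)$ with the following property. Let $\tau\ge0$, and let $\Psi\in H^s_0(B_2)$ satisfy $\cE(\Psi,\varphi)+\tau\int\Psi\varphi\ge0$ for all nonnegative $\varphi\in H_0^s(B_2)$. If $0\le\phi\le\Psi$ and $\phi$ is supported in $B_{3/2}$, then
$$\beta_r*\phi\le C\Psi\quad\text{a.e., whenever $r\le r_0$ and $\tau r^{2s}\le1$.}$$
\end{lemma}

\begin{proof}
Let $p_t$ be the inverse Fourier transform of $e^{-t\psi}$. By \eqref{ell}, we have $p_t\le Ct^{-n/2s}$, $p_t(0)\ge ct^{-n/2s}$ and $|\nabla p_t|\le Ct^{-(n+1)/2s}$. Hence $p_{2t}(x)\ge c_1t^{-n/2s}$ for $|x|\le c_0t^{1/2s}$.

Let $S_t$ be the semigroup of the form $\cE$ on $H^s_0(B_2)$. It has a symmetric kernel with $0\le q_t(x,y)\le p_t(x-y)$; see \cite{FOT}. If $\zeta\in C_c^\infty(B_2)$ is a cut-off function equal to $1$ in $B_{7/4}$, then $S_t1\ge S_t\zeta\ge\zeta-t\|L\zeta\|_{L^\infty}$. So $1-S_t1\le Ct$ in $B_{7/4}$. For a.e. $x,y\in B_{7/4}$, therefore,
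\begin{align*}
p_{2t}(x-y)-q_{2t}(x,y)&=\int\big(p_t(x-z)-q_t(x,z)\big)p_t(z-y)\,dz\\
&\quad+\int q_t(x,z)\big(p_t(z-y)-q_t(z,y)\big)\,dz\le Ct^{1-n/2s}.
\end{align*}
Define $t$ by $r=c_0t^{1/2s}$. If $r_0$ is small, we deduce that $q_{2t}(x,y)\ge cr^{-n}$ for such $x,y$ with $|x-y|\le r$. Thus $\beta_r*\phi\le CS_{2t}\phi\le CS_{2t}\Psi$.

Finally, the assumption on $\Psi$ shows that $t\mapsto e^{-\tau t}\int\Psi S_t\varphi$ is nonincreasing for every $\varphi\ge0$. Hence $S_{2t}\Psi\le e^{2\tau t}\Psi\le C\Psi$.
\end{proof}

\section{The semiconvexity estimate}\label{s:key}

\begin{proof}[Proof of Theorem \ref{key}]
Let $V=f'(u)\ge0$. Since $A_h$ commutes with $L$,
\begin{equation}\label{eqw}
Lw=Vw-D+A_hg\quad\text{in }B_4,
\end{equation}
where
$$
D(x)=h^{-2}\int_{B_1}\int_{u(x)}^{u(x+hz)}\big(f'(t)-f'(u(x))\big)\,dt\;k(z)\,dz.
$$
The functions $w$, $V$, $D$ are bounded, and $D\ge0$ by convexity.

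\step1 For every $\chi\in C_c^\infty(B_4)$,
\begin{equation}\label{cacc}
Q(\chi w_+)\le C_\chi m^2.
\end{equation}

As in \cite[Lemma 2.1]{DDW}, we start from the identity $\cE(v,\chi^2v)=\cE(\chi v)-\mathcal R(v)$, where
$$
\mathcal R(v)=\int v^2\,a\nabla\chi\cdot\nabla\chi+\frac12\iint v(x)v(x+z)\big(\chi(x+z)-\chi(x)\big)^2\nu(dz)\,dx.
$$
Note that $|\mathcal R(v)|\le\cE(\chi)\|v\|_{L^\infty}^2$. The right-hand side of \eqref{eqw} lies in $H^{-s}_{loc}$. Applying the identity to mollifications of $w$ thus shows that $w\in H^s_{loc}(B_4)$. So \eqref{eqw} may be tested with any $H^s$ function compactly supported in $B_4$.

We test it with $\chi^2w_+$. Since $D\ge0$ and $\cE(w_-,\chi^2w_+)\le0$,
\begin{equation}\label{c1}
\cE(\chi w_+)\le\int V\chi^2w_+^2+\mathcal R(w_+)+C_\chi e\,\cE(\chi w_+)^{1/2}.
\end{equation}
Stability gives $\int V\chi^2\le\cE(\chi)$, so \eqref{c1} implies $\cE(\chi w_+)^{1/2}\le C_\chi(\|w\|_{L^\infty}+e)$. The last term in \eqref{c1} is therefore at most $C_\chi m^2$. Separating $|z|\le1$ from $|z|>1$, and using \eqref{nu} and the Cauchy-Schwarz inequality in $x$, we also find $\mathcal R(w_+)\le C_\chi m^2$. This proves \eqref{cacc}.

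\step2 Let $\phi=\eta w_+$. For $\tau\ge0$, let $\Psi_\tau$ be the minimizer of
$$J(v)=\cE(v)+\tau\int v^2\quad\text{in }\{v\in H_0^s(B_2):v\ge\phi\}.$$
Then Lemma \ref{harnack} applies to $\Psi_\tau$ and $\phi$, and
\begin{equation}\label{defect}
\int\big(D+(V+\tau)w_-\big)\Psi_\tau\le Cm\,\cE(\phi)^{1/2}.
\end{equation}

Write $\Psi=\Psi_\tau$. The first claim holds because $\Psi+\varphi$ is a competitor for every nonnegative $\varphi\in H^s_0(B_2)$. Since $J(\Psi)\le J(\phi)$ and $\Psi\ge\phi\ge0$, we also have $\cE(\Psi)\le\cE(\phi)$.

Fix $\chi\in C_c^\infty(B_4)$ with $0\le\chi\le1$ and $\chi=1$ in $B_3$, and let $Z=\chi w$. As $Z_-$ vanishes where $\phi>0$, the function $(\Psi-tZ_-)_+$ is a competitor for every $t>0$. Hence
$$J(\Psi)\le J\big((\Psi-tZ_-)_+\big)\le J(\Psi-tZ_-).$$
Letting $t\to0$, we get
\begin{equation}\label{sign}
\cE(Z_-,\Psi)+\tau\int w_-\Psi\le0.
\end{equation}
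Now test \eqref{eqw} with $\Psi$ and write $w=Z_+-Z_-+(1-\chi)w$. Denoting by $Q(\cdot,\cdot)$ the bilinear form of $Q$, we obtain
\begin{multline*}
\int(D+Vw_-)\Psi=-Q(Z_+,\Psi)+\cE(Z_-,\Psi)\\
+\iint\Psi(x)\,\big((1-\chi)w\big)(x+z)\,\nu(dz)\,dx+\langle A_hg,\Psi\rangle.
\end{multline*}
Only $|z|>1$ contributes to the double integral, so the last two terms are at most $Cm\|\Psi\|_{H^s}$. The form $Q$ is nonnegative and $Q\le\cE$. By the Cauchy-Schwarz inequality and Step 1,
$$|Q(Z_+,\Psi)|\le Q(Z_+)^{1/2}Q(\Psi)^{1/2}\le Cm\,\cE(\phi)^{1/2}.$$
Together with \eqref{sign}, this proves \eqref{defect}.

\step3 For $\lambda>0$, let $E_\lambda=\{V>\lambda\}$. Define $D_\lambda$ like $D$, with $f'$ replaced by the nondecreasing function $\one_{\{f'>\lambda\}}$. Then $D_\lambda\ge0$ and
\begin{equation}\label{cake}
\int_0^\infty\one_{E_\lambda}\,d\lambda=V,\qquad\int_0^\infty D_\lambda\,d\lambda=D.
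\end{equation}
We claim that there are constants $K,\lambda_0$ such that, with $R_\lambda=(K/\lambda)^{1/2s}$,
\begin{equation}\label{level}
\int_{E_\lambda}\phi^2\le C\eps^{-n}\int\big(D_\lambda+\one_{E_\lambda}w_-\big)\Psi_0+\|\phi-\beta_{\eps R_\lambda}*\phi\|_{L^2}^2
\end{equation}
for all $\lambda\ge\lambda_0$ and $\eps\in(0,1)$.

Given $K$, define $\lambda_0$ by $13R_{\lambda_0}=r_0$. Let $\lambda\ge\lambda_0$, $R=R_\lambda$ and $x\in B_{3/2}$. Testing stability with a cut-off function of $B_{13R}(x)$ gives
$$|E_\lambda\cap B_{13R}(x)|\le C\lambda^{-1}R^{n-2s}=CK^{-1}R^n.$$
We fix $K$ so large that this is at most $\delta R^n$ and less than $|B_{13R}|$. If $E_\lambda$ is empty, there is nothing to prove. Otherwise $\{f'>\lambda\}=(t_\lambda,\infty)$ for some real $t_\lambda$. The function $v=(u-t_\lambda)_+$ satisfies
$$\{v>0\}=E_\lambda,\qquad A_hv=\one_{E_\lambda}w-D_\lambda.$$
Hence $\one_{E_\lambda}w_+\le(A_hv)_++D_\lambda$ and $(A_hv)_-\le D_\lambda+\one_{E_\lambda}w_-$. By Lemma \ref{sparse},
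$$
\beta_{\eps R}*(\one_{E_\lambda}w_+)\le C\eps^{-n}\,\beta_{13R}*(D_\lambda+\one_{E_\lambda}w_-)\quad\text{in }B_{3/2}.
$$
Multiply by $\phi$, integrate, and move the convolutions onto $\phi$. Since $\phi\le w_+$, and $\beta_{13R}*\phi\le C\Psi_0$ by Lemma \ref{harnack}, we get
$$\int_{E_\lambda}\phi\,(\beta_{\eps R}*\phi)\le C\eps^{-n}\int(D_\lambda+\one_{E_\lambda}w_-)\Psi_0.$$
Now \eqref{level} follows from $\phi^2\le2\phi\,(\beta_{\eps R}*\phi)+(\phi-\beta_{\eps R}*\phi)^2$.

\step4 Proof of \eqref{keya}. We have $|1-\widehat{\beta_1}(\xi)|\le C\min\{1,|\xi|^2\}$. By Plancherel's theorem,
\begin{align*}
\int_0^\infty\|\phi-\beta_{\eps R_\lambda}*\phi\|_{L^2}^2\,d\lambda
&\le C\int|\hat\phi(\xi)|^2\int_0^\infty\min\{1,(\eps R|\xi|)^4\}\frac{dR}{R^{1+2s}}\,d\xi\\
&\le C\eps^{2s}\cE(\phi).
\end{align*}
Integrate \eqref{level} over $\lambda\ge\lambda_0$, and use \eqref{cake} and \eqref{defect} with $\tau=0$:
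$$\int V\phi^2\le\lambda_0\int\phi^2+C\eps^{-n}m\,\cE(\phi)^{1/2}+C\eps^{2s}\cE(\phi).$$
On the other hand, $\cE(\phi)\le\int V\phi^2+Cm^2$ by Step 1. Fixing $\eps$ small, we conclude that $\cE(\phi)\le Cm^2$.

\step5 Proof of \eqref{keyb}. For $r\le r_0$, let $\phi_r$ be a standard mollification of $\phi$ at scale $r$, so that $0\le\phi_r\le C\beta_r*\phi$. Since $\phi=\eta w_-+\eta w$,
$$\int\phi^2=\int\phi(\phi-\phi_r)+\int\eta w_-\phi_r+\int(u-b)A_h(\eta\phi_r).$$
By \eqref{keya}, the first term is at most $Cr^sm^2$. By Lemma \ref{harnack} and \eqref{defect} with $\tau=r^{-2s}$, the second is at most $C\int w_-\Psi_\tau\le Cr^{2s}m^2$. By \eqref{rho}, the third is at most $C_rm\|u-b\|_{L^1(B_3)}$. Taking $r$ small and using Young's inequality, we obtain \eqref{keyb}.
\end{proof}

\section{The local case}\label{s:loc}

\begin{proof}[Proof of Theorem \ref{H3}]
Let $F=f(u)\ge0$. Given $B_r(y)\subset B_{3/4}$, rescale this ball to $B_6$. Since $\nu=0$, the values of $u$ outside $B_6$ play no role, and we may modify them so that Theorem \ref{key} applies. Letting $h\to0$, we find in the rescaled variables
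\begin{equation}\label{locest}
\|F\|_{H^1(B_1)}\le C\|F\|_{L^2(B_5)},\qquad\|F\|_{L^2(B_1)}\le\eps\|F\|_{L^2(B_5)}+C_\eps\|u\|_{L^1(B_3)}.
\end{equation}
In the original variables, the second inequality gives
$$r^{2+n/2}\|F\|_{L^2(B_{r/6}(y))}\le\eps\,r^{2+n/2}\|F\|_{L^2(B_r(y))}+C_\eps\|u\|_{L^1(B_1)}.$$
By the absorption lemma, $\|F\|_{L^2(B_{2/3})}\le C\|u\|_{L^1(B_1)}$. The first inequality in \eqref{locest} and a covering then bound $F=-\Delta u$ in $H^1(B_{3/5})$. The $H^3$ estimate follows by elliptic regularity.

For the optimality, it suffices to treat $n=2$ and add dummy variables. For small $r>0$, let $\tau=(32\log^2r)^{-1}$, and let $U$ be the radial solution of
$$-\Delta U=1+\tau U_+^2,\qquad U(0)=1.$$
Then $U$ is decreasing and $1-|x|^2/2\le U\le1-|x|^2/4$. The function $u=r^2U(\cdot/r)$ satisfies $|u|\le1$ in $B_1$ and solves \eqref{loc} with $f(t)=1+\tau r^{-4}t_+^2$. It is stable in $B_1$ by the planar Hardy inequality, since
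$$f'(u)\le2\tau r^{-2}\one_{B_{2r}}\le\frac1{4|x|^2\log^2|x|}.$$
However, $-\Delta u-1=\tau U_+^2(\cdot/r)$ is supported in $\overline{B_{2r}}$, and its $H^{1+\eps}$ norm is at least $c\tau r^{-\eps}$. This tends to infinity as $r\to0$.
\end{proof}

\section{Entire solutions}\label{s:ent}

\begin{proof}[Proof of Theorem \ref{liou}]
Let $\gamma=0$ in the first case and $\gamma=\frac{2s}{p-1}$ in the second. In both cases $n\le4+2s+2\gamma$.

\step1 For all $x_0\in\R^n$ and $R>0$,
\begin{equation}\label{avg}
\int_{B_R(x_0)}|u|\le CR^{n-\gamma}.
\end{equation}
Here $C$ may depend on $u$ and $p$, so the first case is obvious. In the second, take a cut-off function $\zeta$ of $B_R(x_0)$ and an integer $j\ge\frac p{p-1}$. By convexity, $L\zeta^j\le j\zeta^{j-1}L\zeta\le CR^{-2s}\zeta^{j/p}$. So $\int u^p\zeta^j\le CR^{-2s}\int u\zeta^{j/p}$, and \eqref{avg} follows from H\"older's inequality.

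\step2 $u$ is subharmonic.

By the linear theory, $u\in C^\theta(\R^n)$. Fix $h>0$, and let $w=A_hu$ and
$$N(R)=\sup_{x_0}\|w_+\|_{L^2(B_R(x_0))}<\infty.$$
For $R\ge h$, apply Theorem \ref{key} to $u(x_0+R\,\cdot)$, with $h/R$ in place of $h$. Here $e=0$ and $m\le CR^{2-n/2}N(R)$. Taking the supremum over $x_0$ in \eqref{keyb}, with $\eps$ small, we get $R^{2-n/2}N(R)\le CR^{-\gamma}$. Then \eqref{keya} gives
\begin{equation}\label{decay}
\|\eta(\cdot/R)\,w_+\|_{\dot H^s(\R^n)}\le CR^{-s}N(R)\le CR^{\frac n2-2-s-\gamma}.
\end{equation}

We claim that $R^{-s}N(R)\to0$ as $R\to\infty$. This is clear if $n<4+2s+2\gamma$. In case of equality, \eqref{decay} and Sobolev's inequality give $w_+\in L^q(\R^n)$, where $q=\frac{2n}{n-2s}$. Split $w_+$ into a compactly supported part and a part which is small in $L^q$. The claim then follows from H\"older's inequality.

By \eqref{decay}, $w_+$ is constant. If this constant were positive, $w$ would be equal to it. This is impossible, since $\int w\,\eta(\cdot/R)=O(R^{n-2})$ by \eqref{rho}. So $A_hu\le0$, and letting $h\to0$ we get $\Delta u\ge0$.

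\step3 $u$ is constant.

Step 2 applies to $u(Tx)$ for every invertible matrix $T$. Hence $\operatorname{tr}(MD^2u)\ge0$ in the sense of distributions for all positive definite $M$, and $u$ is convex. Being bounded, $u$ is constant. In the second case, the equation forces this constant to be zero.
\end{proof}

\section{Blow-up analysis}\label{s:blow}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\theta<\min\{1,2+s-\frac n2\}$, we can fix $q\in[2,\infty)$ such that $H^s(\R^n)\subset L^q(\R^n)$ and $\theta<2-n/q$.

\step1 Let $v_i$ be stable solutions of $L_iv_i=f_i(v_i)+g_i$ in $B_{R_i}$, where the $L_i$ satisfy \eqref{ell}. Assume that
$$[v_i]_{C^\theta(\R^n)}\le1,\qquad R_i\to\infty,\qquad\|g_i\|_{L^\infty(B_{R_i})}\to0,$$
and that $v_i\to v$ locally uniformly. Then $v$ is constant.

Fix $h\in(0,1]$ and let $w_i=A_hv_i$, so that $|w_i|\le Ch^{\theta-2}$. Set
$$N_i=\sup_{x\in\R^n}(1+|x|)^{-s}\|(w_i)_+\|_{L^2(B_1(x))}.$$
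The points with $|x|>R_i-5$ contribute $o(1)$ to this supremum as $i\to\infty$. If $|x|\le R_i-5$, we apply Theorem \ref{key} in $B_5(x)$. By \eqref{nu}, and since $h$ is fixed, the corresponding quantity $m$ satisfies
$$m\le C(1+|x|)^sN_i+o(1),$$
uniformly in $x$. Using \eqref{keyb} with $\eps$ small and $b=v_i(x)$, we deduce that $N_i\le\frac12N_i+C+o(1)$. So $\limsup N_i\le C$, where $C$ does not depend on $h$.

By dominated convergence, $w_i\to A_hv$ pointwise. Hence \eqref{keya} and Fatou's lemma give
$$\|(A_hv)_+\|_{L^q(B_1)}\le C\quad\text{for all }h\in(0,1].$$
For each $R\ge1$, the function $R^{-\theta}v(R\,\cdot)$ is a limit of the same kind. Applying the last bound to it, with $h/R$ in place of $h$, we find
$$\|(A_hv)_+\|_{L^q(B_R)}\le CR^{\theta-2+n/q}.$$
Letting $R\to\infty$ and then $h\to0$, we see that $v$ is subharmonic. The same argument, with another $\Lambda$, applies to $\|T\|^{-\theta}v(Tx)$ for every invertible $T$. So $v$ is convex. Since it grows at most like $|x|^\theta$ and $\theta<1$, it is constant.

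\step2 For every $\eps>0$ there is $C_\eps$ such that every stable solution $u\in C^\theta(\R^n)$ of \eqref{eq} in $B_1$ satisfies
\begin{equation}\label{almost}
[u]_{C^\theta(B_{1/2})}\le\eps[u]_{C^\theta(\R^n)}+C_\eps\big(\|u\|_{L^1(B_1)}+\|g\|_{L^\infty(B_1)}\big).
\end{equation}

Suppose not. After normalization, there are stable solutions $u_i$, with varying $L_i$, $f_i$ and $g_i$, such that
$$[u_i]_{C^\theta(\R^n)}=1,\qquad[u_i]_{C^\theta(B_{1/2})}>\eps,\qquad\|u_i\|_{L^1(B_1)}+\|g_i\|_{L^\infty(B_1)}\to0.$$
In particular $u_i\to0$ uniformly in $B_{1/2}$. Choose $x_i,y_i\in B_{1/2}$ such that $|u_i(x_i)-u_i(y_i)|>\eps r_i^\theta$, where $r_i=|x_i-y_i|$. Then $r_i\to0$. Along a subsequence, the functions
$$v_i(x)=r_i^{-\theta}\big(u_i(x_i+r_ix)-u_i(x_i)\big)$$
satisfy the assumptions of Step 1, with sources $r_i^{2s-\theta}g_i(x_i+r_ix)$. Their limit vanishes at the origin and has modulus at least $\eps$ at some point of $\partial B_1$. This is a contradiction.

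\step3 End of proof. Let $u$ be as in the theorem. By the linear theory, $[u]_{C^\theta(B_{3/4})}$ is finite. In the general case, let $M=\|u\|_{L^\infty(\R^n)}+\|g\|_{L^\infty(B_1)}$. Under the additional assumption on $\nu$, let $M$ instead be the quantity in parentheses in \eqref{est2}.

Given $B_r(y)\subset B_{3/4}$, let $\tilde u(x)=u(y+rx/6)$, and let $\tilde\nu$ be the rescaled L\'evy measure. Take a cut-off function $\chi\in C_c^\infty(B_3)$ equal to $1$ in $B_2$. Then $\chi\tilde u$ is a stable solution in $B_1$, with source
$$(r/6)^{2s}g(y+rx/6)+\int\big((1-\chi)\tilde u\big)(x+z)\,\tilde\nu(dz).$$
In both cases this source is bounded by $Cr^{-n}M$, and so is $\|\tilde u\|_{L^1(B_6)}$. Moreover,
$$[\chi\tilde u]_{C^\theta(\R^n)}\le C[\tilde u]_{C^\theta(B_6)}+C\|\tilde u\|_{L^1(B_6)}.$$
Thus \eqref{almost} yields
$$r^{n+\theta}[u]_{C^\theta(B_{r/12}(y))}\le C\eps\,r^{n+\theta}[u]_{C^\theta(B_r(y))}+C_\eps M.$$
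By the absorption lemma, $[u]_{C^\theta(B_{1/2})}\le CM$. Both \eqref{est1} and \eqref{est2} now follow from the interpolation inequality $\|u\|_{L^\infty(B_{1/2})}\le\eps[u]_{C^\theta(B_{1/2})}+C_\eps\|u\|_{L^1(B_{1/2})}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{univ}]
Fix a nonzero cut-off function $\zeta\in C_c^\infty(B_1)$, and let $\omega(x)=(1+|x|)^{-n-2s}$. By the lower bound on $\nu$ and Young's inequality,
$$L\zeta^2=2\zeta L\zeta-\int\big(\zeta(\cdot+z)-\zeta\big)^2\nu(dz)\le C\zeta-2c\,\omega\le C'\zeta^2-c\,\omega.$$
Testing the equation with $\zeta^2$ gives $c\int u\,\omega\le\int(C'u-f(u))\zeta^2$. We conclude by \eqref{est2}.
\end{proof}

\section{Construction of stable solutions below the Joseph-Lundgren exponent}\label{s:con}

\begin{proof}[Proof of Theorem \ref{counter}]
Let
$$d=\frac{n-2s}2,\qquad\gamma=\frac{2s}{p-1},\qquad\alpha=d-\gamma.$$
Until Step 4 we take $p=p_{JL}(n,s)$, so that equality holds in \eqref{JL}. By \cite[Theorem 1.2]{DDW}, the equation $(-\Delta)^su=u^p$ then has a bounded positive stable solution. Theorem \ref{liou} therefore implies that
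\begin{equation}\label{alpha}
\alpha>2.
\end{equation}

Let $Y$ be a real spherical harmonic of even degree $\ell\ge2$, such that $Y^2$ has mean value $1$. Let $L_\delta$ be the operator with symbol
$$|\xi|^{2s}\big(1+\delta Y(\xi/|\xi|)\big).$$
Since $s$ is not an integer, the Funk-Hecke formula shows that $\int_{S^{n-1}}|\omega\cdot\xi|^{2s}Y(\omega)\,d\omega$ is a nonzero multiple of $|\xi|^{2s}Y(\xi/|\xi|)$. So, for small $\delta$, the symbol has the form \eqref{stable}, with a positive density $c+c'\delta Y$. We shall first fix $\ell$ large and then $\delta$ small.

\step1 The action of $L_\delta$ on homogeneous functions.

Let $Y_j$ be a spherical harmonic of even degree $j$, and let $0<t<n$. The Fourier transform of $|x|^{-t}Y_j(x/|x|)$ is $c_j(t)|\xi|^{t-n}Y_j(\xi/|\xi|)$, where
$$
c_j(t)=(-1)^{j/2}\pi^{n/2}2^{n-t}\frac{\Gamma(\frac{j+n-t}2)}{\Gamma(\frac{j+t}2)},\qquad|c_j(t)|\asymp(1+j)^{\frac n2-t};
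$$
see \cite[Chapter IV]{SW}. Let $C_t$ be the operator on even functions on the sphere which multiplies the harmonics of degree $j$ by $c_j(t)$. For $0<t<2d$,
$$
L_\delta\big(|x|^{-t}U\big)=|x|^{-t-2s}(M_t+\delta N_t)U,\qquad M_t=C_{t+2s}^{-1}C_t,\quad N_t=C_{t+2s}^{-1}\,Y\,C_t.
$$
Multiplication by $Y$ shifts degrees by at most $\ell$. So, by Stirling's formula, $M_t$ and $N_t$ are bounded from $H^{k+2s}(S^{n-1})$ to $H^k(S^{n-1})$ and depend continuously on $t$. We work with even functions and a fixed $k>n+2$.

The eigenvalues of $M_t$ are
\begin{equation}\label{eig}
\lambda_j(t)=2^{2s}\,G\Big(\frac{j+t}2\Big)\,G\Big(\frac{j+2d-t}2\Big),\qquad G(x)=\frac{\Gamma(x+s)}{\Gamma(x)}.
\end{equation}
They increase with $j$ and are comparable to $(1+j)^{2s}$. Equality in \eqref{JL} reads
$$p\lambda_0(\gamma)=\lambda_0(d)=:\kappa.$$
Furthermore, $N_t1=b_tY$ and the mean value of $N_tY$ is $b_t'$, where $b_t=c_0(t)/c_\ell(t+2s)$ and $b_t'=c_\ell(t)/c_0(t+2s)$. Thus
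\begin{equation}\label{bb}
b_tb_t'=\lambda_0(t)\lambda_\ell(t),\qquad|b_t|\asymp\ell^{\,s-(d-t)},\qquad|b_t'|\asymp\ell^{\,s+(d-t)}.
\end{equation}

\step2 A homogeneous solution.

The function $u_*=\lambda_0(\gamma)^{\frac1{p-1}}|x|^{-\gamma}U$ solves $L_\delta u_*=u_*^p$ if
\begin{equation}\label{U}
(M_\gamma+\delta N_\gamma)U=\lambda_0(\gamma)U^p.
\end{equation}
At $\delta=0$ and $U=1$, the linearized operator is $M_\gamma-\kappa$. It is invertible on even functions, because
$$\lambda_0(\gamma)<\kappa<\kappa\,\frac{n-\gamma}{n-2s-\gamma}=\lambda_2(\gamma).$$
The implicit function theorem gives a positive solution $U=1+\delta u_1Y+\delta^2U_2+O(\delta^3)$. It persists, and varies continuously, when $p$ is changed slightly.

Write $\lambda=\lambda_\ell(\gamma)$, and denote mean values by a bar. The terms of order $\delta$ in \eqref{U} give
$$u_1=-\frac{b_\gamma}{\lambda-\kappa}=O(\ell^{-s-\alpha}).$$
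The mean value of the terms of order $\delta^2$ gives, by \eqref{bb},
$$(p-1)\overline{U_2}=\frac{b'_\gamma u_1}{\lambda_0(\gamma)}-\frac{p(p-1)}2u_1^2=-\frac\lambda{\lambda-\kappa}+O(u_1^2).$$
Hence $pu_*^{p-1}=|x|^{-2s}W$, where $W=\kappa U^{p-1}=\kappa+\delta w_1Y+\delta^2W_2+O(\delta^3)$ and
\begin{equation}\label{W}
w_1=O(\ell^{-s-\alpha}),\qquad\overline{W_2}=-\frac{\kappa\lambda}{\lambda-\kappa}+O(\ell^{-2s-2\alpha}).
\end{equation}
Among the implied constants, only those in $O(\delta^3)$ depend on $Y$.

\step3 If $\ell$ is large and $\delta>0$ is small, there is $\Phi>0$ such that
\begin{equation}\label{super}
(M_d+\delta N_d-W)\Phi>0\quad\text{on }S^{n-1}.
\end{equation}

Write $\tilde\lambda=\lambda_\ell(d)$ and take
$$\Phi=1+\delta\phi_1Y+\delta^2\Phi_2,\qquad\phi_1=-\frac{b_d-w_1}{\tilde\lambda-\kappa}.$$
The terms of order $1$ and $\delta$ in \eqref{super} then vanish. The operator $M_d-\kappa$ is invertible on functions of mean zero. So we can choose $\Phi_2$ such that the left-hand side of \eqref{super} equals $\delta^2\sigma+O(\delta^3)$, where $\sigma$ is the constant
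$$\sigma=\phi_1(b_d'-w_1)-\overline{W_2}.$$
By \eqref{bb} and \eqref{W},
$$
\sigma=\frac{\kappa\lambda}{\lambda-\kappa}-\frac{\kappa\tilde\lambda}{\tilde\lambda-\kappa}+O(\ell^{-2s-\alpha})
=\frac{\kappa^2(\tilde\lambda-\lambda)}{(\lambda-\kappa)(\tilde\lambda-\kappa)}+O(\ell^{-2s-\alpha}).
$$
Since $(\log G)''(x)\sim-s/x^2$ as $x\to\infty$, formula \eqref{eig} gives $\log(\tilde\lambda/\lambda)\sim s\alpha^2/\ell^2$. Therefore
$$\sigma\ge c\,\ell^{-2s-2}-C\ell^{-2s-\alpha}.$$
By \eqref{alpha}, $\sigma>0$ for large $\ell$. We fix such an $\ell$, and \eqref{super} follows for small $\delta$.

\step4 A stable singular solution with $p<p_{JL}(n,s)$.

Fix $\delta$ and $\Phi$, and let $L=L_\delta$. By continuity, \eqref{super} remains true for some $p\in(p_S,p_{JL}(n,s))$, with $W=p\lambda_0(\gamma)U^{p-1}$. We keep this $p$ from now on. The positive function $\Theta=|x|^{-d}\Phi$ satisfies $L\Theta\ge pu_*^{p-1}\Theta$ away from the origin. Multiplying by $\varphi^2/\Theta$ and using Picone's inequality, we get
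\begin{equation}\label{stab}
p\int u_*^{p-1}\varphi^2\le\cE(\varphi)
\end{equation}
for $\varphi\in C_c^\infty(\R^n\setminus\{0\})$. Since $n>2s$, this extends by density to all $\varphi\in H^s(\R^n)$.

\step5 A bounded stable solution.

We follow \cite[Section 7]{DDW}, which uses ideas from \cite{BCMR,BV}. Note that $u_*\in H^s_{loc}$, since $\gamma<d$. For $\eps>0$, let
$$\bar u_\eps=(u_*^{1-p}+\eps)^{-\frac1{p-1}}\le u_*.$$
This is a bounded concave function of $u_*$, with derivative $(\bar u_\eps/u_*)^p$. So $L\bar u_\eps\ge\bar u_\eps^p$. Monotone iteration gives a solution of
$$Lu_\eps=u_\eps^p\ \text{ in }B_1,\qquad\bar u_\eps-u_\eps\in H_0^s(B_1),\qquad0\le u_\eps\le\bar u_\eps.$$

We claim that $m_\eps=\|u_\eps\|_{L^\infty}\to\infty$ as $\eps\to0$. Otherwise, along a sequence, $u_\eps$ is bounded in $L^\infty$ and $\bar u_\eps-u_\eps$ is bounded in $H^s$. In the limit we obtain a bounded solution $u_0\le u_*$ in $B_1$, such that $z=u_*-u_0$ belongs to $H^s_0(B_1)$. As $u_*$ is unbounded, $z\not\equiv0$. By strict convexity,
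$$\cE(z)=\int(u_*^p-u_0^p)z<p\int u_*^{p-1}z^2,$$
which contradicts \eqref{stab}.

The functions $v_\eps(x)=m_\eps^{-1}u_\eps(m_\eps^{-1/\gamma}x)$ solve $Lv=v^p$ in balls which exhaust $\R^n$. They satisfy $0\le v_\eps\le\min\{1,u_*\}$, and each of them exceeds $1/2$ somewhere in the bounded set $\{u_*\ge1/2\}$. By the linear H\"older estimate, a subsequence converges locally uniformly to a nonzero entire solution $v$, with $0\le v\le\min\{1,u_*\}$. This solution is positive by the strong maximum principle, and it is stable by \eqref{stab}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} D. R. Adams and L. I. Hedberg, \emph{Function spaces and potential theory}, Springer, 1996.

\bibitem{BCMR} H. Brezis, T. Cazenave, Y. Martel and A. Ramiandrisoa, \emph{Blow up for $u_t-\Delta u=g(u)$ revisited}, Adv. Differential Equations \textbf{1} (1996), 73--90.

\bibitem{BV} H. Brezis and J. L. V\'azquez, \emph{Blow-up solutions of some nonlinear elliptic problems}, Rev. Mat. Univ. Complut. Madrid \textbf{10} (1997), 443--469.

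\bibitem{CC} X. Cabr\'e and A. Capella, \emph{Regularity of radial minimizers and extremal solutions of semilinear elliptic equations}, J. Funct. Anal. \textbf{238} (2006), 709--733.

\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton and J. Serra, \emph{Stable solutions to semilinear elliptic equations are smooth up to dimension 9}, Acta Math. \textbf{224} (2020), 187--252.

\bibitem{CSP} X. Cabr\'e and T. Sanz-Perela, \emph{A universal H\"older estimate up to dimension 4 for stable solutions to half-Laplacian semilinear equations}, J. Differential Equations \textbf{317} (2022), 153--195.

\bibitem{CSV} E. Cinti, J. Serra and E. Valdinoci, \emph{Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. \textbf{112} (2019), 447--504.

\bibitem{CR} M. G. Crandall and P. H. Rabinowitz, \emph{Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems}, Arch. Rational Mech. Anal. \textbf{58} (1975), 207--218.

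\bibitem{DDW} J. D\'avila, L. Dupaigne and J. Wei, \emph{On the fractional Lane-Emden equation}, Trans. Amer. Math. Soc. \textbf{369} (2017), 6087--6104. Numbering refers to the 2014 arXiv version.

\bibitem{DF} L. Dupaigne and A. Farina, \emph{Classification and Liouville-type theorems for semilinear elliptic equations in unbounded domains}, Anal. PDE \textbf{15} (2022), 551--566.

\bibitem{Fa} A. Farina, \emph{On the classification of solutions of the Lane-Emden equation on unbounded domains of $\R^N$}, J. Math. Pures Appl. \textbf{87} (2007), 537--561.

\bibitem{FR} X. Fern\'andez-Real and X. Ros-Oton, \emph{Integro-differential elliptic equations}, Progress in Mathematics 350, Birkh\"auser, 2024.

\bibitem{FF} A. Figalli and F. Franceschini, \emph{Stable semilinear elliptic equations: $\eps$-regularity \`a la Brezis and dimensional bounds for the singular set}, arXiv:2606.21546.

\bibitem{FOT} M. Fukushima, Y. Oshima and M. Takeda, \emph{Dirichlet forms and symmetric Markov processes}, 2nd ed., de Gruyter, 2011.

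\bibitem{Ne} G. Nedev, \emph{Regularity of the extremal solution of semilinear elliptic equations}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000), 997--1002.

\bibitem{RO} X. Ros-Oton, \emph{Regularity for the fractional Gelfand problem up to dimension 7}, J. Math. Anal. Appl. \textbf{419} (2014), 10--19.

\bibitem{RS1} X. Ros-Oton and J. Serra, \emph{The extremal solution for the fractional Laplacian}, Calc. Var. Partial Differential Equations \textbf{50} (2014), 723--750.

\bibitem{RS2} X. Ros-Oton and J. Serra, \emph{Regularity theory for general stable operators}, J. Differential Equations \textbf{260} (2016), 8675--8715.

\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations \textbf{5} (1997), 391--407.

\bibitem{SW} E. M. Stein and G. Weiss, \emph{Introduction to Fourier analysis on Euclidean spaces}, Princeton University Press, 1971.

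\bibitem{X} Y. Xiao, \emph{Universal H\"older estimates for stable solutions to semilinear equations of fractional order}, arXiv:2610.24727.

\end{thebibliography}

\end{document}
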